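\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\dd{\mathrm{d}}
\def\ee{\mathrm{e}}
\def\E{\mathbb{E}}
\renewcommand{\P}{\mathbb P}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}

\newenvironment{pf}[1]{\trivlist\item[\hskip\labelsep{\bf #1}]\ignorespaces}
{\hfill$\square$\endtrivlist}

\begin{document}

\title{Explosion of age dependent\\ branching processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A branching process explodes when infinitely many individuals are born in a
finite time. We give a necessary and sufficient condition for the explosion of a
Bellman-Harris process, with no assumption on the offspring distribution or on
the lifetime distribution. The process explodes if and only if the series
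$\sum(\log m_n)/\alpha_n$ converges, where $m_n$ is the ratio of two consecutive
Seneta-Heyde constants and $\alpha_n$ is the Malthusian parameter which
corresponds to the mean $m_n$. The remainders of the series yield non asymptotic
bounds of the explosion time. As a consequence, we characterize the offspring
distributions for which explosion is equivalent to min-summability, which answers
a question of Amini, Devroye, Griffiths and Olver. Finally, we give a necessary
and sufficient condition for the explosion of a general Crump-Mode-Jagers process.
The proofs compare generating functions with explicit semigroups, as Piau did to
bound harmonic moments.
\end{abstract}

\section*{Introduction}

In an age dependent, or Bellman-Harris, branching process, each individual lives
for a random time and is then replaced by a random number of children. The first
thing to decide about such a model is whether the population stays finite at all
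times. Equivalently, one puts i.i.d.\ lengths on the edges of a Galton-Watson tree
and one asks whether some infinite ray has finite length. The answer is classical
for exponential lifetimes, and for positive lifetimes when the mean offspring is
finite, see Harris (1963). When the mean is infinite, the answer depends on a
balance between large families and short lives. Since Sevast'yanov (1967), this
balance has been determined under various assumptions, which ask either that the
lifetime distribution be regular at zero or that the offspring distribution have a
very heavy tail. We determine it for every pair of distributions.

Our method resembles one used for a different problem. To bound the harmonic moments of non
homogeneous Galton-Watson processes, Piau (2005) compares the generating function
of each generation with an element of an explicit semigroup, which need not be a
probability generating function itself. Since composition is monotone, a
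comparison checked on one generation carries over to any number of generations,
without loss. This suits explosion, where infinitely many generations fit in a
bounded time, so that even a constant factor lost at each generation can change
the answer. We use one semigroup indexed by the ages of the parents, and a second
one indexed by the generations.

\section{Results}
\label{s.res}

Let $Z$ denote a random variable with values in $\{0,1,2,\ldots\}$ such that
$1<\E(Z)\le\infty$, and $W$ a random variable with values in $[0,\infty)$ which is
not almost surely zero. The edges of a Galton-Watson tree with offspring $Z$ carry
independent copies of $W$. The birth time of a vertex is the sum of the weights
between the root and this vertex. Let $B_n$ denote the first birth time in
generation $n$, with $B_n=\infty$ if this generation is empty. The explosion time
is
$$
B:=\lim_{n\to\infty}B_n.
$$
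The process is \emph{explosive} if $\P(B<\infty)>0$. In this case $B$ is almost
surely finite on the event of survival, since $\P(B=\infty)$ is a fixed point of
the generating function of $Z$. The explosion time of the Bellman-Harris process
with offspring $Z$ and lifetime $W$ is distributed like the sum of $B$ and of an
independent copy of $W$, hence both models explode or neither does.

Let
$$
H(u):=1-\E((1-u)^Z),\qquad u\in[0,1].
$$
The function $H$ is increasing and strictly concave. Its positive fixed point
$\sigma$ is the survival probability of the tree.

\begin{definition}
\label{d.1}
Fix $y_0$ in $(0,\sigma)$. For every $n\ge0$, define $y_{n+1}$, $m_n$, $\alpha_n$
and $\tau_n$ by
$$
H(y_{n+1})=y_n,\qquad m_n:=\frac{y_n}{y_{n+1}},\qquad
m_n\,\E(\ee^{-\alpha_nW})=1,\qquad \tau_n:=\frac{\log m_n}{\alpha_n}.
$$
If $m_n\,\P(W=0)\ge1$, set $\alpha_n:=\infty$ and $\tau_n:=0$. Finally, let
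$S_n:=\sum_{k\ge n}\tau_k$.
\end{definition}

The sequence $(y_n)$ decreases to $0$, and $m_n=H(y_{n+1})/y_{n+1}$ increases from
$m_0>1$ to $\E(Z)$. Thus $(\alpha_n)$ is nondecreasing. Since
$a\mapsto-\log\E(\ee^{-aW})$ is concave and vanishes at $0$, the sequence
$(\tau_n)$ is nonincreasing. One can think of $1/y_n$ as the size of generation
$n$, and of $\tau_n$ as the time needed to grow from $1/y_n$ to $1/y_{n+1}$ at the
Malthusian rate $\alpha_n$. Our main result is the following.

\begin{theorem}
\label{t.a}
For every $Z$ and $W$, the process is explosive if and only if
$$
\sum_{n\ge0}\frac{\log m_n}{\alpha_n}<\infty.
$$
\end{theorem}

In particular, the nature of the series does not depend on $y_0$.

\subsection{Explosion times}

The proof of theorem~\ref{t.a} is quantitative. It locates the quantiles of $B$ as
follows.

\begin{theorem}
\label{t.b}
Assume that $S_0$ and every $\alpha_n$ are finite. Let $p:=1-H(1/m_0)$, which is
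positive. Then, for every $n\ge0$,
$$
\P\left(B\le\frac{S_{n+2}}2\right)\le y_n,
\qquad
\P\left(B\le8S_n+\frac2{\alpha_n}\log\frac8{p\,y_n^2}\right)\ge\frac{y_n}2.
$$
\end{theorem}

\subsection{Min-summability}

Following Amini, Devroye, Griffiths and Olver (2013), say that $(Z,W)$ is
\emph{min-summable} if, almost surely on survival, the sum over $n$ of the smallest
weight of an edge of generation $n$ is finite. This is necessary for explosion.
These authors prove that it is also sufficient, for every $W$, when $Z$ is
\emph{plump}, that is, when there exists a positive $\varepsilon$ such that
$\P(Z\ge k^{1+\varepsilon})\ge1/k$ for every large $k$. They ask for a
characterization of the offspring distributions for which the equivalence holds.
Here is the answer.

\begin{theorem}
\label{t.c}
For every $Z$, the following assertions are equivalent.
\begin{enumerate}
\item[\bf (i)] For every $W$, the process is explosive if and only if $(Z,W)$ is
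min-summable.
\item[\bf (ii)] There exists a positive integer $C$ such that $m_{Cn}\ge1/y_n$ for
every large $n$.
\item[\bf (iii)] There exists a positive integer $C$ such that $y_{Cn}\le(y_n)^n$
for every large $n$.
\end{enumerate}
\end{theorem}

\subsection{General branching processes}
\label{ss.cmj}

In a general, or Crump-Mode-Jagers, branching process, the ancestor is born at
time $0$ and each individual has children at the ages given by an independent copy
of a point process $(T_i)$ on $[0,\infty)$. The ages and their number may depend on
each other in any way. Let $N(t)$ denote the number of indices $i$ such that
$T_i\le t$. We assume that every $N(t)$ is almost surely finite and that
$\P(N(0)=0)>0$, since otherwise explosion occurs for trivial reasons. The
definitions of $B_n$, of $B$ and of explosiveness are unchanged. The previous model
is the case when there are $Z$ children and their ages are i.i.d.\ copies of $W$.

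\begin{definition}
\label{d.2}
Let $a>0$ and $w\ge0$. Erase every child born when its parent is older than $w$,
and keep each child born at an age $T\le w$ with probability $\ee^{-aT}$,
independently. Let $\rho(a,w)$ denote the survival probability of the resulting
Galton-Watson process. Thus $\rho(a,w)$ is the largest fixed point in $[0,1]$ of
$$
F_{a,w}(u):=1-\E\Bigl(\,\prod_{T_i\le w}(1-u\,\ee^{-aT_i})\Bigr).
$$
\end{definition}

\begin{theorem}
\label{t.d}
A general branching process is explosive if and only if there exist numbers
$a_j>0$ and $w_j\ge0$ such that
$$
\Sigma:=\sum_{j\ge0}\left(w_j+\frac1{a_j}\log\frac1{\rho(a_{j+1},w_{j+1})}\right)
<\infty.
$$
For any such numbers, $\P(B\le\Sigma)\ge\rho(a_0,w_0)$.
\end{theorem}

As soon as the offspring has a moment of some positive order, one can choose
$a_j=2^j$ and the condition becomes an integral test.

\begin{theorem}
\label{t.e}
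Let $b>0$. If a general branching process is explosive, then
\begin{equation}
\label{e.int}
\int_1^\infty\log\frac1{\rho(a,b)}\,\frac{\dd a}{a^2}<\infty.
\end{equation}
Conversely, if (\ref{e.int}) holds and if $\E(N(b)^\delta)$ is finite for some
positive $\delta$, the process is explosive.
\end{theorem}

The converse is false without the moment assumption, even for i.i.d.\ ages, see
proposition~\ref{p.fail}. Hence theorems~\ref{t.a} and~\ref{t.d} do not reduce to
this test.

\subsection{Related studies}

For exponential lifetimes, explosion is equivalent to the convergence at $0$ of
the integral of $1/(H(u)-u)$, see Harris (1963). Sevast'yanov (1967) treats
lifetimes whose distribution function behaves like a power at $0$. Grey (1974)
proves comparison theorems and shows that every offspring distribution of infinite
mean is explosive for some positive lifetime. Let $Q$ denote the quantile function
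of $W$. Vatutin (1976, 1987) proves that the convergence at $0$ of the integral of
$Q(u/H(u))/u$ implies explosion, and proves the converse under additional
assumptions. Bramson (1978) and Dekking and Host (1991) study the critical case
$\E(Z)\,\P(W=0)=1$, under moment assumptions on $Z$.

The work closest to ours is Amini et al.\ (2013), which allows every $W$ and every
plump $Z$. This paper also gives an example where assertion (i) of
theorem~\ref{t.c} holds although the generations grow only like
$\exp(\exp((\log n)^2))$, and shows that (i) fails when $(\log n)^2$ is replaced by
a quantity of smaller order. Assertion (iii) accounts for this scale.
Proposition~\ref{p.ex} describes a simple family where the threshold of explosion
lies strictly between Vatutin's sufficient condition and min-summability.

As regards general processes, Komj\'athy (2016) develops comparison methods and
settles several epidemic models. Alsmeyer, Kolesko, Meiners and Stonner (2025)
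consider the critical case $\E(N(0))=1$, where they give sufficient conditions,
and a characterization when $(T_i)$ is a Poisson process. To our knowledge,
integral tests for general processes, akin to (\ref{e.int}), go back to Grishechkin
(1987). We have not been able to consult this paper, and we claim no priority for
theorem~\ref{t.e}, which we include because it follows quickly from our proofs. We
know of no earlier criterion which covers every $(Z,W)$, or every point process.

We borrow the following ideas. Piau (2005) uses the semigroups
$$
g_{c,m}(u)=u/(m-(m-1)u^c)^{1/c},\qquad g_{c,m}\circ g_{c,m'}=g_{c,mm'}.
$$
We use the linear fractional case $c=1$ in lemmas~\ref{l.lf} and~\ref{l.grow}. We note
that the dilations $u\mapsto u/m$, which also appear in our proofs, are
the limits of $g_{c,m^c}$ on $[0,1)$ when $c\to\infty$. Linear fractional bounds of
generating functions also appear in Agresti (1974). The use of sub- and
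supersolutions to study explosion is due to Sevast'yanov and Grey, and truncations
of the ages are used in most of the papers above. The constants $y_n$, and the
martingale in the proof of lemma~\ref{l.ms}, come from Seneta (1968) and Heyde
(1970), see Schuh and Barbour (1977) for infinite means. Lemma~\ref{l.ms} is a
version of a criterion of Amini et al. Our proofs rely on none of these results.

\subsection{Plan}

Section~\ref{s.2} contains the comparisons with the two semigroups, and the proof
that the condition of theorem~\ref{t.d} is sufficient. We prove theorems~\ref{t.a}
and~\ref{t.b} in section~\ref{s.3}, and theorem~\ref{t.c} in section~\ref{s.4}. In
section~\ref{s.5}, we complete the proof of theorem~\ref{t.d} and we prove
theorem~\ref{t.e}. Section~\ref{s.6} is devoted to examples, including the critical
case.

\section{From one generation to the explosion time}
\label{s.2}

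In this section, we consider a general branching process. Let
$\phi_n(t):=\P(B_n\le t)$ and $\phi(t):=\P(B\le t)$. These functions are
nondecreasing and right continuous, they vanish on $(-\infty,0)$, and $\phi_n$
decreases to $\phi$. Since every $N(t)$ is finite, conditioning on the first
generation yields
\begin{equation}
\label{e.fix}
\phi_n\ge\phi_{n+1}=K\phi_n,\quad\phi=K\phi,\quad\mbox{where}\
K\psi(t):=1-\E\Bigl(\prod_i(1-\psi(t-T_i))\Bigr).
\end{equation}
If $\psi$ is an exponential of rate $a$, then $\psi(t-T)$ is the image of $\psi(t)$
by the dilation of ratio $\ee^{-aT}$. This is why the functions $F_{a,w}$ appear.

One has $F_{a,w}(u)=1-\E((1-u)^L)$, where $L$ is the number of children which are
kept in definition~\ref{d.2}. Thus $F_{a,w}$ is concave and, for $u$ in $[0,1]$,
\begin{equation}
\label{e.rho}
F_{a,w}(u)\ge u\quad\mbox{if and only if}\quad u\le\rho(a,w).
\end{equation}
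Both $F_{a,w}$ and $\rho(a,w)$ are nonincreasing in $a$ and nondecreasing in $w$.
Furthermore, $\P(L=0)=1-F_{a,w}(1)$ is positive, because $\P(N(0)=0)$ is positive
and $N(w)$ is finite.

\subsection{Results}

For every positive $m$ and every $\theta$ in $[0,1]$, let
$$
g_m(\theta):=\theta/(m-(m-1)\theta).
$$
The map $g_m$ divides $\theta/(1-\theta)$ by $m$, hence $g_m\circ g_{m'}=g_{mm'}$.

\begin{lemma}
\label{l.lf}
Let $F(u):=1-\E((1-u)^L)$, where $L$ is a nonnegative integer valued random
variable such that $\P(L=0)\ge p>0$. Let $y$ in $(0,1]$.

{\bf (1)} If $F(y)\ge y$, then $F(\theta y)\ge y\,g_m(\theta)$ for every $\theta$ in
$[0,1]$, with $m:=1/(1+py)$.

{\bf (2)} If $F(y)\ge y-p\,y^2/4$, then $F(y/2)\ge y/2$.
\end{lemma}

The next lemma bounds the time which $\phi_n$ needs to climb from one level to
another. The bound does not depend on $n$.

\begin{lemma}
\label{l.grow}
Let $a>0$, $w\ge0$ and $n\ge0$. If $\phi_n(t)\ge z>0$, then
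$$
\phi_n\left(t+w+\frac1a\log\frac1z\right)\ge\rho(a,w).
$$
\end{lemma}

\begin{proposition}
\label{p.suf}
If the sum $\Sigma$ of theorem~\ref{t.d} is finite, then
$\phi(\Sigma)\ge\rho(a_0,w_0)$ and the process is explosive.
\end{proposition}

In the opposite direction, we use the exponentials which touch $\phi$ from above.

\begin{lemma}
\label{l.touch}
Assume that the process is explosive. For every $a>0$, there exists $t(a)\ge0$ such
that $0<\phi(t(a))\le\rho(a,t(a))$ and, for every real $t$,
\begin{equation}
\label{e.touch}
\phi(t)\le\phi(t(a))\,\ee^{a(t-t(a))}.
\end{equation}
\end{lemma}

\subsection{Proofs}

\begin{pf}{Proof of lemma~\ref{l.lf}}
The function $R(u):=F(u)/u=\sum_{k\ge0}\P(L>k)(1-u)^k$ is convex on $(0,1]$ and
$R(1)\le1-p$. Assume that $R(y)\ge1-\eta$ with $0\le\eta<p$. Then $y<1$ and, for
$0<u\le y$,
$$
R(u)\ge R(y)+(y-u)\,\frac{R(y)-R(1)}{1-y}\ge1-\eta+(y-u)(p-\eta).
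$$
For $\eta=0$, this yields $R(u)\ge1+p(y-u)\ge(1+py)/(1+pu)$, which is part (1) for
$u=\theta y$. For $\eta=py/4$, this yields $R(y/2)\ge1-py/4+3py/8\ge1$, which is
part (2).
\end{pf}

\begin{pf}{Proof of lemma~\ref{l.grow}}
Let $F:=F_{a,w}$ and $y:=\rho(a,w)$. We can assume that $y$ is positive. Let $m<1$
be given by part (1) of lemma~\ref{l.lf}, and
$$
t':=t+w+a^{-1}\log(1/z),\qquad v(r):=y\,\ee^{a(r-t')}.
$$
Then $v\le y$ on $[t,t']$, and $v\le z\le\phi_n$ on $[t,t+w]$.

Assume that $\phi_n\ge\theta v$ on $[t,t']$, for some $\theta$ in $(0,1]$. Let $r$ in
$[t+w,t']$. If $T_i\le w$, then $r-T_i$ belongs to $[t,t']$, hence
$\phi_n(r-T_i)\ge\theta\,v(r)\,\ee^{-aT_i}$. We use successively (\ref{e.fix}), where
we discard the other children, the concavity of $F$, and lemma~\ref{l.lf}. This
yields
$$
\phi_n(r)\ge F(\theta\,v(r))\ge\frac{v(r)}y\,F(\theta y)\ge g_m(\theta)\,v(r).
$$
The inequality $\phi_n\ge g_m(\theta)\,v$ holds on $[t,t+w]$ as well, since
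$g_m(\theta)\le1$. Thus one can replace $\theta$ by $g_m(\theta)$ in our assumption.

The assumption holds for $\theta=z$. By the semigroup property, it holds for
$\theta=g_{m^k}(z)$, for every $k$. Since $g_{m^k}(z)\to1$ when $k\to\infty$, one gets
$\phi_n(t')\ge v(t')=y$.
\end{pf}

\begin{pf}{Proof of proposition~\ref{p.suf}}
Let $\rho_j:=\rho(a_j,w_j)$. Since $\Sigma$ is finite, $\rho_j$ is positive for every
$j\ge1$, and $w_j\to0$. Fix $n$. If the Galton-Watson process associated to
$(a_j,w_j)$ survives, then $B_n\le n\,w_j$. Hence $\phi_n(n\,w_j)\ge\rho_j$. Apply
lemma~\ref{l.grow} to $(a_{j-1},w_{j-1})$, then to $(a_{j-2},w_{j-2})$, and so on down
to $(a_0,w_0)$. This yields $\phi_n(n\,w_j+\Sigma)\ge\rho_0$. Letting $j\to\infty$, then
$n\to\infty$, one gets $\phi(\Sigma)\ge\rho_0$. The same argument without the pair
$(a_0,w_0)$ yields $\phi(\Sigma)\ge\rho_1>0$.
\end{pf}

\begin{pf}{Proof of lemma~\ref{l.touch}}
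The function $t\mapsto\phi(t)\,\ee^{-at}$ is upper semicontinuous, vanishes on
$(-\infty,0)$, goes to $0$ at infinity, and is not identically zero. Let $t(a)$
denote a point where it is maximal. Then (\ref{e.touch}) holds and $y:=\phi(t(a))$ is
positive. Furthermore, $\phi(t(a)-T_i)$ is at most $y\,\ee^{-aT_i}$, and is zero if
$T_i>t(a)$. Hence (\ref{e.fix}) yields $y\le F_{a,t(a)}(y)$, and (\ref{e.rho})
concludes the proof.
\end{pf}

\section{The age dependent case}
\label{s.3}

We come back to the model defined by $(Z,W)$, for which
$$
\phi(t)=H\bigl(\E(\phi(t-W))\bigr),\qquad
F_{a,w}(u)=H\bigl(u\,\E(\ee^{-aW};W\le w)\bigr).
$$

\subsection{Results}

In both lemmas below, we assume that every $\alpha_n$ is finite. Recall that
$p=1-H(1/m_0)$.

\begin{lemma}
\label{l.rho}
For every $n\ge0$ and $w\ge0$, $\rho(\alpha_n,w)\le y_n$. Furthermore,
$$
\rho(\alpha_n,w)\ge\frac{y_n}2\quad\mbox{for}\quad
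w=\frac1{\alpha_n}\log\frac4{p\,y_{n+1}}.
$$
\end{lemma}

If the process is explosive, let $s_n$ denote the largest number such that, for
every real $t$,
\begin{equation}
\label{e.sn}
\phi(t)\le y_n\,\ee^{\alpha_n(t-s_n)}.
\end{equation}
The next lemma compares $s_n$ with $s_{n+2}$. Skipping one index is what allows for
arbitrarily heavy tails.

\begin{lemma}
\label{l.two}
If the process is explosive, then $s_n\ge0$ and $s_n\ge s_{n+2}+\tau_{n+2}$ for every
$n\ge0$.
\end{lemma}

\subsection{Proofs}

\begin{pf}{Proof of lemma~\ref{l.rho}}
Let $F:=F_{\alpha_n,w}$. Then $F(u)\le H(u/m_n)$. If $u>y_n$, then $u/m_n>y_{n+1}$.
Since $H(v)/v$ is strictly decreasing and equals $m_n$ at $v=y_{n+1}$, this implies
that $H(u/m_n)<u$. The first assertion follows.

For the given value of $w$,
$$
\E(\ee^{-\alpha_nW};W\le w)\ge\frac1{m_n}-\ee^{-\alpha_nw}
=\frac1{m_n}\left(1-\frac{p\,y_n}4\right).
$$
By the concavity of $H$,
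$F(y_n)\ge H(y_{n+1}(1-p\,y_n/4))\ge y_n-p\,y_n^2/4$. Since
$F(1)\le H(1/m_0)=1-p$, part (2) of lemma~\ref{l.lf} and (\ref{e.rho}) yield the
second assertion.
\end{pf}

\begin{pf}{Proof of lemma~\ref{l.two}}
By (\ref{e.touch}), inequality (\ref{e.sn}) is an equality at $t^*:=t(\alpha_n)$. By
lemmas~\ref{l.touch} and~\ref{l.rho}, $\phi(t^*)\le y_n$. Hence $s_n\ge t^*\ge0$.

Let $s:=s_{n+2}+\tau_{n+2}$. We claim that, for every $t\le s$,
\begin{equation}
\label{e.claim}
\phi(t)\le y_{n+1}\,\ee^{\alpha_n(t-s_{n+2})}\le y_n\,\ee^{\alpha_n(t-s)}.
\end{equation}
The second inequality holds because $\alpha_n\tau_{n+2}\le\alpha_n\tau_n=\log m_n$. If
$t\le s_{n+2}$, the first inequality follows from (\ref{e.sn}) at rank $n+2$, since
$y_{n+2}\le y_{n+1}$ and $\alpha_{n+2}\ge\alpha_n$. If $s_{n+2}\le t\le s$, it follows from
the bound
$$
\phi(t)\le\phi(s)=H\bigl(\E(\phi(s-W))\bigr)
\le H\bigl(y_{n+2}\,\ee^{\alpha_{n+2}\tau_{n+2}}\,\E(\ee^{-\alpha_{n+2}W})\bigr),
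$$
whose right hand side is $H(y_{n+2})=y_{n+1}$. This proves the claim.

If $t^*\le s$, then (\ref{e.claim}) at $t^*$ shows that $s_n\ge s$. Otherwise,
$s_n\ge t^*>s$.
\end{pf}

\begin{pf}{Proof of theorems~\ref{t.a} and~\ref{t.b}}
Assume first that some $\alpha_n$ is infinite. Then $\tau_k=0$ for every $k\ge n$, hence
$S_0$ is finite. On the other hand, $\E(Z)\,\P(W=0)>m_n\,\P(W=0)\ge1$, hence the edges
of weight zero form a supercritical Galton-Watson tree and $\P(B=0)$ is positive.
From now on, every $\alpha_n$ is finite.

Assume that the process is explosive. By lemma~\ref{l.two}, and because $(\tau_k)$ is
nonincreasing,
$$
s_n\ge\tau_{n+2}+\tau_{n+4}+\cdots\ge S_{n+2}/2.
$$
Thus $S_0$ is finite and $\phi(S_{n+2}/2)\le\phi(s_n)\le y_n$.

Conversely, assume that $S_0$ is finite. Since $\log m_k\ge\log m_0>0$, this implies
that $\alpha_k\to\infty$. Fix $n$, let $n_0:=n$, and let $n_{j+1}$ denote the smallest
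index $k$ such that $\alpha_k\ge2\alpha_{n_j}$. Let $a_j:=\alpha_{n_j}$ and let $w_j$
denote the value of $w$ which lemma~\ref{l.rho} associates to $n_j$. Then
$\rho(a_j,w_j)\ge y_{n_j}/2$. Since $n_j+1\le n_{j+1}$, the term of rank $j$ of $\Sigma$
is at most
$$
\frac1{a_j}\log\frac8{p\,y_{n_{j+1}}^2}
=\frac1{a_j}\Bigl(\log\frac8{p\,y_n^2}+2\sum_{n\le k<n_{j+1}}\log m_k\Bigr).
$$
The sum of all the numbers $1/a_j$ is at most $2/\alpha_n$. If $n_i\le k<n_{i+1}$, the
sum of $1/a_j$ over the indices $j$ such that $n_{j+1}>k$ is at most
$2/a_i\le4/\alpha_k$. Hence
$$
\Sigma\le\frac2{\alpha_n}\log\frac8{p\,y_n^2}+8S_n.
$$
By proposition~\ref{p.suf}, the process is explosive and the second bound of
theorem~\ref{t.b} holds.
\end{pf}

\section{From the series to min-summability}
\label{s.4}

For $u$ in $(0,1)$, let $Q(u):=\inf\{t\,;\,\P(W\le t)\ge u\}$. We express both properties
in terms of $Q$. We use repeatedly that, if $(c_n)$ is nonnegative and nonincreasing
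and $C$ is a positive integer, the series $\sum c_n$ and $\sum c_{Cn}$ have the same
nature.

\subsection{Results}

\begin{lemma}
\label{l.q}
For every $n\ge0$,
$$
\frac{\log m_0}{\log(2m_0)}\,Q\left(\frac1{2m_n}\right)\le\tau_n\le
2\,Q\left(\frac1{\sqrt{m_n}}\right).
$$
\end{lemma}

\begin{lemma}
\label{l.ms}
Almost surely on survival, the series of the smallest weights of the generations
has the same nature as $\sum Q(y_n)$. Hence $(Z,W)$ is min-summable if and only if
$\sum Q(y_n)$ converges, and this holds whenever the process is explosive.
\end{lemma}

\subsection{Proofs}

\begin{pf}{Proof of lemma~\ref{l.q}}
If $\alpha_n$ is infinite, then $Q(1/(2m_n))=0=\tau_n$. Otherwise, since
$\P(W<Q(u))\le u\le\P(W\le Q(u))$,
$$
u\,\ee^{-\alpha_nQ(u)}\le1/m_n\le u+\ee^{-\alpha_nQ(u)}.
$$
Use the first inequality for $u=1/\sqrt{m_n}$. Use the second one for $u=1/(2m_n)$,
together with $m_n\ge m_0$.
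\end{pf}

\begin{pf}{Proof of lemma~\ref{l.ms}}
Extend $(y_n)$ to negative indices by the relation $y_n=H(y_{n+1})$. Then
$y_{-k}\to\sigma$ when $k\to\infty$. Let $Z_n$ denote the size of generation $n$. For
every integer $k$, $((1-y_{n+k})^{Z_n})_{n\ge0}$ is a bounded martingale of mean
$1-y_k$. Hence $y_{n+k}\,Z_n$ converges almost surely to a limit $V_k$ in $[0,\infty]$,
and $\E(\ee^{-V_k})=1-y_k$. In particular,
$$
\P(V_k=\infty)\le y_k\le\P(V_k>0).
$$
Since $V_k=0$ on extinction, almost surely on survival there exists $k\ge0$ such that
$V_{-k}>0$ and $V_k<\infty$.

Realize the weights as the images by $Q$ of independent uniform random variables, and
let $U_n$ denote the smallest of these uniform variables in generation $n$.
Conditionally on an infinite tree, the events $\{Z_nU_n<n^{-2}\}$ and $\{Z_nU_n>n\}$
have probabilities at most $n^{-2}$ and $\ee^{-n}$. By the Borel-Cantelli lemma, there
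exists a random positive $c$ such that, for every large $n$,
$$
c\,y_{n+k}/n^2\le U_n\le n\,y_{n-k}/c.
$$
Since $y_{j+1}\le y_j/m_0$ for $j\ge0$, this implies that
$y_{2n}\le U_n\le y_{\lfloor n/2\rfloor}$ for every large $n$. The smallest weight of
generation $n$ is $Q(U_n)$, hence the first assertion holds. The last assertion
follows from the inequality $\sum Q(U_n)\le B$.
\end{pf}

\begin{pf}{Proof of theorem~\ref{t.c}}
Assume (ii). Since $(m_n)$ increases, $y_{3n}\le y_0\,(y_n/y_0)^3\le y_n^2$ for every large
$n$. Hence $m_{3Cn}\ge1/y_n^2$ and, by lemma~\ref{l.q}, $\tau_{3Cn}\le2Q(y_n)$. By
lemma~\ref{l.ms} and theorem~\ref{t.a}, min-summability implies explosion. Thus (i)
holds.

Assume that (ii) fails. There exists an increasing sequence $(n_k)_{k\ge1}$ of positive
integers such that $m_{2^kn_k}<1/y_{n_k}$ and $y_{2n_k}\le y_{n_k}/2$. The function
$$
Q(u):=\sum_{k\ge1}\frac1{2^k\,n_k}\,\mathbf 1\{u>y_{2n_k}\}
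$$
is bounded, positive, nondecreasing and left continuous, hence it is the quantile
function of a positive random variable $W$. On the one hand,
$\sum_{n\ge0}Q(y_n)=\sum_{k\ge1}2^{1-k}$ is finite, hence $(Z,W)$ is min-summable. On the
other hand, $1/(2m_n)>y_{2n_k}$ for every $n\le2^kn_k$. Thus every $k$ contributes at
least $1$ to $\sum_nQ(1/(2m_n))$, which diverges. By lemma~\ref{l.q} and
theorem~\ref{t.a}, the process is not explosive. Thus (i) fails.

Finally, let $\ell_n:=\log(1/y_n)$, whose increments $\log m_n$ increase. If (ii) holds,
then $\ell_{(C+1)n}\ge n\log m_{Cn}\ge n\,\ell_n$ for every large $n$, which is (iii). If
(iii) holds, two applications yield $\ell_{C^2n}\ge Cn^2\ell_n$. Hence, for every large
$n$,
$$
\log m_{C^2n}\ge(\ell_{C^2n}-\ell_0)/(C^2n)\ge\ell_n,
$$
which is (ii).
\end{pf}

One recovers the theorem of Amini et al.\ as follows. Since
$H(u)\ge(1-\ee^{-1})\,\P(Z\ge1/u)$, for every plump $Z$ there exists $\gamma<1$ such that
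$H(u)\ge u^\gamma$ for small $u$. Then $y_{n+1}\le y_n^{1/\gamma}$ for every large $n$,
hence (iii) holds with $C=2$.

\section{The general case}
\label{s.5}

It remains to construct the sequences of theorem~\ref{t.d} for an explosive process.
If $\phi(0)$ is positive, the children born at age $0$ form a Galton-Watson process
which survives with probability $\phi(0)$, hence $\rho(a,w)\ge\phi(0)$ for every $a$ and
$w$. Then $a_j=2^j$ and $w_j=0$ are suitable, and (\ref{e.int}) holds.

\subsection{Results}

In both lemmas below, the process is explosive and $\phi(0)=0$. With the notation of
lemma~\ref{l.touch}, let
$$
t_i:=t(2^i),\qquad x_i:=\log\frac1{\phi(t_i)},\qquad
D(i,k):=\sum_{j=i}^k2^{-j}x_j.
$$

\begin{lemma}
\label{l.dya}
The series $\sum2^{-i}x_i$ converges, $t_i\to0$ and $x_i\to\infty$. For every $k>i$,
$t_i-t_k\le2D(i,k)$.
\end{lemma}

The pairs $(2^i,t_i)$ are not suitable in general, because $\sum t_i$ may diverge. The
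next lemma shows that either the late children can be erased, or they are so numerous
that one can jump directly to a later index.

\begin{lemma}
\label{l.step}
For every large $i$, there exist $k>i$, $a>0$ and $w\ge0$ such that
$$
\rho(a,w)\ge\ee^{-3x_i},\qquad w+\frac{x_k}a\le24\,D(i,k)+\frac1{x_i}.
$$
\end{lemma}

\subsection{Proofs}

\begin{pf}{Proof of lemma~\ref{l.dya}}
We first check that $\phi(t)>0$ for every $t>0$. On $\{B<\infty\}$, K\"onig's lemma
provides an infinite line of descent whose birth times are bounded, hence convergent.
The process issued from some individual of this line has an explosion time at most
$t$. There are countably many individuals and each of them starts a copy of the
process, hence $\phi(t)$ cannot be zero.

By (\ref{e.touch}), $d_i:=t_i+2^{-i}x_i$ is the minimum over $t$ of
$t+2^{-i}\log(1/\phi(t))$. Hence $d_i\to0$, $t_i\to0$, and $\phi(t_i)\to\phi(0)=0$. Using
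$t=t_i$ in the minimum $d_{i+1}$, and $t=t_{i+1}$ in the minimum $d_i$, one gets
$$
2^{-i-1}x_i\le d_i-d_{i+1},\qquad t_i-t_{i+1}\le2^{-i}x_{i+1}.
$$
It remains to sum these inequalities.
\end{pf}

\begin{pf}{Proof of lemma~\ref{l.step}}
Let $p:=1-F_{1,1}(1)$, $t:=t_i$, $y:=\ee^{-x_i}$ and
$w^*:=6\cdot2^{-i}x_i+1/x_i$. We assume that $i$ is so large that
$$
t\le1,\qquad w^*\le1,\qquad x_i\ge2,\qquad x_i\,y\le p/4.
$$
Let $\mathcal S$ denote the set of the numbers $s=2^rw^*$, for integers $r\ge0$, such
that $s<t$. This set has at most $1+\log_2x_i\le x_i$ elements, and $[0,t]$ is covered by
$[0,w^*]$ and by the intervals $(s,2s]$ for $s$ in $\mathcal S$. We split the children
accordingly in the equation $y=K\phi(t)$. We use (\ref{e.touch}) for the first interval,
the monotonicity of $\phi$ for the others, and the inequality
$1-\prod(1-c_j)\le\sum c_j$. This yields
\begin{equation}
\label{e.split}
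y\le F_{2^i,w^*}(y)+\sum_{s\in\mathcal S}\E\bigl(1-(1-\phi(t-s))^{N(2s)}\bigr).
\end{equation}

Assume first that every term of the sum is at most $y^3$. Then
$F_{2^i,w^*}(y)\ge y-p\,y^2/4$, and $F_{2^i,w^*}(1)\le1-p$. By lemma~\ref{l.lf},
$\rho(2^i,w^*)\ge y/2\ge y^3$. Hence $k=i+1$, $a=2^i$ and $w=w^*$ are suitable.

Assume now that the term of some $s$ in $\mathcal S$ is greater than $y^3$, and let
$z:=\phi(t-s)$. Let $k$ denote the smallest index $k>i$ such that $t_k\le t-s/2$. Then
$t_{k-1}>t-s/2$. Inequality (\ref{e.touch}) for the rates $2^i$ and $2^{k-1}$ yields
$$
z\le\exp(-2^is)\le y^6,\qquad z\le\exp(-2^{k-2}s).
$$
Let $a:=2^{k-4}$ and $w:=2s$. Then $y^3\ge\sqrt z$ and $\ee^{-aw}\ge\sqrt z$, hence
$$
F_{a,w}(y^3)\ge\E\bigl(1-(1-z)^{N(2s)}\bigr)\ge y^3.
$$
By (\ref{e.rho}), $\rho(a,w)\ge y^3$. Finally, $w\le4(t_i-t_k)\le8D(i,k)$ by
lemma~\ref{l.dya}, and $x_k/a\le16D(i,k)$.
\end{pf}

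\begin{pf}{Proof of theorem~\ref{t.d}}
In view of proposition~\ref{p.suf} and of the remark which opens this section, we assume
that the process is explosive and that $\phi(0)=0$. Start from a large index $k_0$.
Given $k_j$, let $i_j\ge k_j$ denote the largest index $i$ such that $x_i\le2x_{k_j}$.
Lemma~\ref{l.step} applied to $i_j$ provides $k_{j+1}>i_j$, $a_j$ and $w_j$. Then
$$
\log\frac1{\rho(a_{j+1},w_{j+1})}\le3x_{i_{j+1}}\le6x_{k_{j+1}},
$$
hence the term of rank $j$ of $\Sigma$ is at most $144\,D(i_j,k_{j+1})+6/x_{i_j}$. Each
integer belongs to at most two of the intervals $[i_j,k_{j+1}]$, hence
$\sum_jD(i_j,k_{j+1})$ converges by lemma~\ref{l.dya}. By the maximality of $i_j$, both
$x_{k_{j+1}}$ and $x_{i_{j+1}}$ are greater than $2x_{k_j}$, hence $\sum_j1/x_{i_j}$
converges as well.
\end{pf}

\begin{pf}{Proof of theorem~\ref{t.e}}
Let $r_j:=\rho(2^j,b)$. By monotonicity, (\ref{e.int}) is equivalent to the convergence
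of $\sum2^{-j}\log(1/r_j)$.

Assume that the process is explosive. We have already dealt with the case $\phi(0)>0$.
If $\phi(0)=0$, then $t_j\le b$ for every large $j$, hence $r_j\ge\ee^{-x_j}$ by
lemma~\ref{l.touch}. Thus every $r_j$ is positive, and the series converges by
lemma~\ref{l.dya}.

Conversely, assume that the series converges and that $M:=1+\E(N(b)^\delta)$ is finite,
with $\delta\le1$ without loss of generality. For every $w\le b$ and every $u$ in $[0,1]$,
$$
F_{a,b}(u)-F_{a,w}(u)\le\E\bigl(\min\{1,N(b)\,\ee^{-aw}\}\bigr)\le M\,\ee^{-\delta aw}.
$$
Let $p:=1-F_{1,b}(1)$, $a_j:=2^j$, and define $w_j$ by
$M\ee^{-\delta a_jw_j}=p\,r_j^2/4$. Then $\sum w_j$ converges. For every large $j$,
$w_j\le b$ and lemma~\ref{l.lf} yields $\rho(a_j,w_j)\ge r_j/2$. Hence $\Sigma$ is finite
once finitely many pairs are discarded, and proposition~\ref{p.suf} applies.
\end{pf}

\section{Examples}
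\label{s.6}

We write $f\asymp g$ when $f/g$ stays between two finite positive constants.

\subsection{Results}

In our first example, $Z$ has infinite mean and is not plump, and the distribution of
$W$ is flat at zero.

\begin{proposition}
\label{p.ex}
Let $0<\gamma<1$ and $\beta>0$. Assume that, when $u\to0$ and $t\to0$,
$$
\log(H(u)/u)\asymp(\log(1/u))^\gamma,\qquad\log(1/\P(W\le t))\asymp t^{-\beta}.
$$
Then the process is explosive if and only if $\beta<\gamma/(1-\gamma)$. By contrast,
Vatutin's integral converges if and only if $\beta<\gamma$, and $(Z,W)$ is min-summable if
and only if $\beta<1/(1-\gamma)$.
\end{proposition}

We turn to the critical case, when each individual has on average one child at age
zero.

\begin{proposition}
\label{p.cri}
{\bf (1)} Assume that $\mu:=\E(Z)$ is finite, that $\mu\,\P(W=0)=1$, and that
$\P(0<W\le t)\asymp t^\beta$ when $t\to0$, with $\beta>0$. The process is explosive if and
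only if
$$
\int_0^1\left(\mu-\frac{H(u)}u\right)^{1/\beta}\frac{\dd u}u<\infty.
$$
For $\beta=1$, this means that $Z\log Z$ is integrable.

{\bf (2)} Consider a general process such that $\E(N(0))=1$ and $\E(N(b)^{1+\delta})$ is
finite, for some positive $b$ and $\delta$. The process is explosive if and only if
$$
\int_1^\infty|\log\varepsilon(a)|\,\frac{\dd a}{a^2}<\infty,\quad\mbox{where}\quad
\varepsilon(a):=\E\Bigl(\sum_{0<T_i\le b}\ee^{-aT_i}\Bigr).
$$
\end{proposition}

Finally, the integral test does not decide explosion in general.

\begin{proposition}
\label{p.fail}
There exists $(Z,W)$ such that (\ref{e.int}) holds for every positive $b$ and the
process is not explosive.
\end{proposition}

\subsection{Proofs}

\begin{pf}{Proof of proposition~\ref{p.ex}}
Let $\ell_n:=\log(1/y_n)$. Then $\ell_{n+1}-\ell_n=\log m_n\asymp\ell_{n+1}^\gamma$, hence
$\ell_{n+1}/\ell_n\to1$ and $\ell_{n+1}^{1-\gamma}-\ell_n^{1-\gamma}\asymp1$. Thus
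$\ell_n\asymp n^{1/(1-\gamma)}$. Since $Q(u)\asymp(\log(1/u))^{-1/\beta}$, one has
$Q(y_n)\asymp\ell_n^{-1/\beta}$ and $Q(u/H(u))\asymp(\log(1/u))^{-\gamma/\beta}$, and
lemma~\ref{l.q} yields $\tau_n\asymp\ell_n^{-\gamma/\beta}$. Apply theorem~\ref{t.a} and
lemma~\ref{l.ms}.
\end{pf}

\begin{pf}{Proof of proposition~\ref{p.cri}}
{\bf (1)} When $a\to\infty$,
$$
\E(\ee^{-aW};W>0)=\int_0^\infty\ee^{-s}\,\P(0<W\le s/a)\,\dd s\asymp a^{-\beta}.
$$
At $a=\alpha_n$, the left hand side is $1/m_n-1/\mu$, which goes to $0$. Hence
$\tau_n\asymp(\mu-H(y_{n+1})/y_{n+1})^{1/\beta}$. The function $\mu-H(u)/u$ is increasing
and $m_0\le y_n/y_{n+1}\le\mu$, thus the series of theorem~\ref{t.a} and the integral have
the same nature. For $\beta=1$, the integral equals
$\sum_{k\ge1}\P(Z>k)\,(1+1/2+\cdots+1/k)$.

{\bf (2)} We can assume that $\delta\le1$. Let $M:=\E(N(b)^{1+\delta})$,
$p:=1-F_{1,b}(1)$ and $a\ge1$. The derivative of $F_{a,b}$ at $0$ is $1+\varepsilon(a)$,
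and part (1) of lemma~\ref{l.lf} shows that it is at least $1+p\,\rho(a,b)$. On the other
hand, $1-(1-u)^L\ge Lu-(Lu)^{1+\delta}$ for every integer $L\ge0$, hence
$F_{a,b}(u)\ge(1+\varepsilon(a))\,u-M\,u^{1+\delta}$. Thus
$$
(\varepsilon(a)/M)^{1/\delta}\le\rho(a,b)\le\varepsilon(a)/p,
$$
and theorem~\ref{t.e} yields the result.
\end{pf}

\begin{pf}{Proof of proposition~\ref{p.fail}}
Let $\P(Z\ge k):=1/\log(\ee k)$ for $k\ge1$. There exists a positive $c$ such that
$H(u)\ge c/\log(\ee/u)$ on $(0,1]$. Define $W$ by $Q(u):=1/(n+1)$ on $(y_{n+1},y_n]$ and
$Q(u):=1$ on $(y_0,1)$. Then $\sum Q(y_n)$ diverges, hence the process is not explosive,
by lemma~\ref{l.ms}. For every positive $b$, $\P(W\le b)$ is positive and, for every large
$a$,
$$
F_{a,b}(a^{-2})\ge H\bigl(a^{-2}\,\ee^{-ab}\,\P(W\le b)\bigr)\ge c/(2ab)\ge a^{-2}.
$$
Thus $\rho(a,b)\ge a^{-2}$ for every large $a$, which implies (\ref{e.int}).
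\end{pf}

\section*{References}

\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}

\item Agresti, A. (1974). Bounds on the extinction time distribution of a branching
process. \emph{Adv. Appl. Probab.} 6, 322--335.

\item Alsmeyer, G., Kolesko, K., Meiners, M. and Stonner, J. (2025). Explosion of
Crump-Mode-Jagers processes with critical immediate offspring. Preprint.

\item Amini, O., Devroye, L., Griffiths, S. and Olver, N. (2013). On explosions in
heavy-tailed branching random walks. \emph{Ann. Probab.} 41, 1864--1899.

\item Bramson, M. (1978). Minimal displacement of branching random walk. \emph{Z.
Wahrsch. Verw. Gebiete} 45, 89--108.

\item Dekking, F. M. and Host, B. (1991). Limit distributions for minimal displacement
of branching random walks. \emph{Probab. Theory Related Fields} 90, 403--426.

\item Grey, D. R. (1974). Explosiveness of age-dependent branching processes. \emph{Z.
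Wahrsch. Verw. Gebiete} 28, 129--137.

\item Grishechkin, S. A. (1987). On the regularity of branching processes with several
types of particles. \emph{Theory Probab. Appl.} 31.

\item Harris, T. E. (1963). \emph{The Theory of Branching Processes}. Springer, Berlin.

\item Heyde, C. C. (1970). Extension of a result of Seneta for the super-critical
Galton-Watson process. \emph{Ann. Math. Statist.} 41, 739--742.

\item Komj\'athy, J. (2016). Explosive Crump-Mode-Jagers branching processes.
arXiv:1602.01657.

\item Piau, D. (2005). Harmonic moments of non homogeneous branching processes. arXiv
preprint, October 2005.

\item Schuh, H.-J. and Barbour, A. D. (1977). On the asymptotic behaviour of branching
processes with infinite mean. \emph{Adv. Appl. Probab.} 9, 681--723.

\item Seneta, E. (1968). On recent theorems concerning the supercritical Galton-Watson
process. \emph{Ann. Math. Statist.} 39, 2098--2102.

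\item Sevast'yanov, B. A. (1967). On the regularity of branching processes. \emph{Mat.
Zametki} 1, 53--62.

\item Vatutin, V. A. (1976). A condition for the regularity of a Bellman-Harris branching
process. \emph{Dokl. Akad. Nauk SSSR} 230.

\item Vatutin, V. A. (1987). Sufficient conditions for regularity of Bellman-Harris
branching processes. \emph{Theory Probab. Appl.} 31, 50--57.

\end{list}

\end{document}
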